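\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\tr}{{\rm tr}}

\title[Collapsing with bounded curvature]{Collapsing of negative K\"ahler-Einstein metrics with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

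\begin{document}

\begin{abstract}
We determine when the K\"ahler-Einstein metrics on a degenerating family of canonically polarized manifolds have bounded curvature. For any stable degeneration over an algebraic curve, and any point $x$ of the central fiber, we prove a dichotomy. If the family is toroidal at $x$ up to a finite cover unramified in codimension one, then near $x$ the metrics are uniformly equivalent to explicit semi-flat metrics, and all derivatives of their curvature are bounded. Otherwise the curvature in every neighborhood of $x$ grows at least like $|\log|t||/\log|\log|t||$. In particular, the curvature blows up along an algebraic subset of codimension at least two in the central fiber.
\end{abstract}
\maketitle

\section{Introduction}

A projective $n$-manifold $X$ with ample canonical bundle carries exactly one K\"ahler metric with ${\rm Ric}(\omega)=-\omega$, by the theorem of Aubin and Yau \cite{Au,Y}. This paper is about the curvature of $\omega$ when $X$ degenerates.

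Let $\mathsf{C}$ be a smooth affine curve, $0\in\mathsf{C}$, and let $t$ be a regular function with ${\rm div}(t)=\{0\}$ and $dt$ nowhere zero. We use $t$ as a coordinate on a small disc $\Delta$ around $0$. A \emph{stable degeneration} is a flat projective morphism $\pi:\X\to\mathsf{C}$ from a normal variety of dimension $n+1$, smooth over $\mathsf{C}\setminus\{0\}$, such that $K_{\X}$ is $\Q$-Cartier and $\pi$-ample, and $(\X,X_0)$ is log canonical. Here $X_t$ is the scheme-theoretic fiber. It follows that $X_0$ is reduced and $\X$ is klt. Every algebraic family of canonically polarized manifolds over a punctured curve extends to a stable degeneration after a finite base change (cf. \cite{K2}). We write $\omega_t$ for the K\"ahler-Einstein metric on $X_t$, and
$$L=-\log|t|^2.$$

The study of $\omega_t$ as $t\to0$ began with Tian \cite{Ti}, Leung--Lu \cite{LL} and Ruan \cite{R1} in the normal crossing case. Ruan \cite{R2} extended it to a class of toroidal degenerations. Zhang \cite{Z} described the collapsed limits of simple toroidal degenerations with $\Q$-factorial total space. In these works the hypothesis is imposed on the whole of $\X$, and $\omega_t$ is compared with a global background metric of bounded curvature. The curvature of $\omega_t$ is then bounded too, so the collapsing is of the kind studied by Cheeger and Gromov \cite{CG}. Zhang proposes toroidal degenerations as the algebraic counterpart of their $F$-structures, and expects the theory to extend to degenerations whose central fiber is a general stable variety.

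For general stable degenerations, Berman and Guenancia \cite{BG} constructed the K\"ahler-Einstein metric on $X_0$. Song \cite{S} and Song--Sturm--Wang \cite{SSW} identified it with the non-collapsed part of the limit. Near the points where collapsing occurs there are estimates for the potential \cite{DGG,Ta}, but these do not control the metric. The curvature can be unbounded there: Fu, Hein and Jiang \cite{FHJ} found a Tian--Yau bubble in a family of sextic surfaces. For non-collapsed limits, Donaldson and Sun \cite{DS} proved that the metric singular set is the algebraic singular set. This fails under collapsing, since normal crossing points of $X_0$ need not create any curvature.

We find the correct statement for collapsing degenerations. Call $\pi$ \emph{virtually toroidal} at $x\in X_0$ if, on a finite cover of the germ $(\X,x)$ unramified in codimension one, $X_0$ becomes the toric boundary of a toric variety and $t$ becomes a monomial (see Definition \ref{def}). The next theorem is the global form of our main results, Theorems \ref{main} and \ref{main2}, which are local on $\X$.

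\begin{theorem}\label{thm01}
For a stable degeneration $\pi:\X\to\mathsf{C}$, the following are equivalent.
\begin{itemize}
\item[i)] $\pi$ is virtually toroidal at every point of $X_0$.
\item[ii)] For every $k\geq0$, $\sup_{X_t}|\nabla^k\Rm(\omega_t)|$ is bounded as $t\to0$.
\item[iii)] Along some sequence $t\to0$, $\sup_{X_t}|\Rm(\omega_t)|=o(L/\log L)$.
\end{itemize}
\end{theorem}

Thus the analogy between toroidal degenerations and collapsing with bounded curvature is an equivalence, up to finite quotients. There is also a gap in the possible growth of the curvature. We do not know the optimal rate in iii).

To deduce i) from iii), we use $L^2$ extension on the fibers to produce sections of high symmetric powers of the relative tangent sheaf. These allow us to apply the minimal model program to the coframe bundle and to show that its ring of functions is finitely generated. A Luna slice in the resulting affine variety is the required finite cover. In the other direction, the difficulty is that $\X$ may have arbitrary singularities away from $x$, even along the strata through $x$. We handle them with a barrier constructed by a valuative argument.

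Section 2 states the main theorems and gives examples. Section 3 proves the estimates at virtually toroidal points. Section 4 proves the curvature lower bound at all other points.

\section{Main Theorems}

Throughout, $|t|$ is small and nonzero, and $C,c$ denote positive constants independent of $t$. We write $A\asymp B$ if $cB\leq A\leq CB$. For a nowhere zero holomorphic function $h$, put
$$\gamma(h)=\sqrt{-1}\,d\log h\wedge\overline{d\log h}.$$

\subsection{Toric models and semi-flat metrics}
Let $0\leq d\leq n$, let $M$ be the dual lattice of $\mathbb{Z}^{d+1}$, and let $\sigma\subset\mathbb{R}^{d+1}$ be a strongly convex rational polyhedral cone of dimension $d+1$. It need not be simplicial. Suppose that $u_\sigma\in M$ takes the value $1$ on the primitive generator of every ray of $\sigma$. We call
$$Y={\rm Spec}\,\C[\check\sigma\cap M]\times\C^{n-d},\qquad t=\mathcal{Z}^{u_\sigma},$$
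a \emph{toric model}. Its base point $o$ is the product of the torus fixed point and the origin. Let $u_1,\dots,u_e$ be nonzero generators of the monoid $\check\sigma\cap M$, let $f_a=\mathcal{Z}^{u_a}$, and let $z_j$ be the coordinates on $\C^{n-d}$. The wedge product $\Omega_Y$ of the $dz_j$ and of the logarithmic differentials of a basis of monomials generates $K_Y+Y_0$.

Near $o$, put $\ell_a=-\log|f_a|^2$ and consider on $Y_t$ the K\"ahler metric
$$\varpi_t=\sum_{a=1}^e\frac{\gamma(f_a)}{\ell_a^2}+\sqrt{-1}\sum_{j=1}^{n-d}dz_j\wedge d\bar z_j .$$
It is invariant under a compact $d$-torus, whose orbits are flat.

\subsection{Virtually toroidal points}

\begin{definition}\label{def}
A stable degeneration is \emph{virtually toroidal at} $x\in X_0$ if there are a toric model $Y$ and a finite surjective holomorphic map of germs $q:(Y,o)\to(\X,x)$, \'etale in codimension one, with $t\circ q=\mathcal{Z}^{u_\sigma}$.
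\end{definition}

\begin{theorem}\label{main}
Let $\pi$ be a stable degeneration which is virtually toroidal at $x$. Then $q$ can be chosen so that $q^*\omega_t\asymp\varpi_t$ on a fixed neighborhood of $o$. Moreover, $x$ has a neighborhood $\fU$ in $\X$ such that
$$\sup_{\fU\cap X_t}|\nabla^k\Rm(\omega_t)|\leq C_k\qquad\text{for all }k\geq0.$$
\end{theorem}

Nothing is assumed about the other points of $X_0$. For a fixed log canonical pair, related estimates on the log smooth locus are due to Guenancia and Wu \cite{GW}.

\begin{theorem}\label{main2}
Let $\pi$ be a stable degeneration which is not virtually toroidal at $x$. Then for every neighborhood $\fU$ of $x$ in $\X$ there is $c>0$ such that
$$\sup_{\fU\cap X_t}|\Rm(\omega_t)|\geq c\,\frac{L}{\log L}$$
for all sufficiently small $t\neq0$.
\end{theorem}

Let $\Sigma\subset X_0$ be the set of limits of sequences $p_j\in X_{t_j}$, $t_j\to0$, with $|\Rm(\omega_{t_j})|(p_j)\to\infty$.

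\begin{corollary}\label{coro}
The set $\Sigma$ consists of the points at which $\pi$ is not virtually toroidal. It is Zariski closed, and $\dim_{\C}\Sigma\leq n-2$.
\end{corollary}

\begin{example}
Consider the hypersurfaces $H_1\cdots H_l+tF=0$ in $\mathbb{CP}^{n+1}$, where $n\geq2$, $l\geq n+3$, the $H_i$ are general linear forms, and $F$ is a general form of degree $l$. Then
$$\Sigma=\bigcup_{i<j}\{H_i=H_j=F=0\}.$$
Indeed, outside this set $\pi$ has the local form $t=y_0\cdots y_d$. At a general point of this set, $\X$ is $\{y_1y_2=ty_3\}\times\C^{n-2}$. The smooth locus of this germ is simply connected, so $q$ would be an isomorphism. But a toric model whose central fiber has two components is either smooth or singular in codimension two, and this germ is neither. The family is not toroidal, so the results of \cite{R2,Z} do not apply to it, while Theorem \ref{main} describes $\omega_t$ everywhere away from $\Sigma$.
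\end{example}

\begin{example}
In the family studied in \cite{FHJ}, $X_0$ has a single singular point, a cone over a plane cubic. The Tian--Yau bubble appears there after multiplying $\omega_t$ by $L^{3/2}$. So one should expect a power of $L$ in Theorem \ref{main2}, rather than a power of $1/|t|$.
\end{example}

\section{Proof of Theorem \ref{main}}

\subsection{Background metric}
Choose $m$ and finitely many sections $\Theta_i$ of the line bundle $m(K_\X+X_0)$ which embed $\X$ in a projective space over $\mathsf{C}$. Log canonicity gives the following property.

\begin{itemize}
\item[(LC)] Let $q:\widetilde W\to\X$ be dominant and generically finite, with $\widetilde W$ smooth, and let $\widetilde D\supset q^{-1}(X_0)$ be a reduced simple normal crossing divisor. Then each $q^*\Theta_i$ is a regular section of $m(K_{\widetilde W}+\widetilde D)$.
\end{itemize}

On $X_t$ define a volume form and a K\"ahler metric by
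$$V_t=\Big(\sum_i\big|\Theta_i/(d\log t)^m\big|^2\Big)^{1/m},\qquad \chi_t=\ddb\log V_t.$$
Then $m\chi_t$ is the restriction of the Fubini--Study metric, and
$$\omega_t=\chi_t+\ddb\varphi_t,\qquad \omega_t^n=e^{\varphi_t}V_t .$$
We write $\Delta_t=\tr_{\omega_t}\ddb$. The following rough bounds, which are of the same type as those in \cite{DGG}, hold for every stable degeneration. They will be used in Section 4.

\begin{proposition}\label{rough}
We have $-2n\log L-C\leq\varphi_t\leq C$ and $\omega_t\geq L^{-C}\chi_t$.
\end{proposition}

\begin{proof}
For local regular functions $x_1,\dots,x_n$ on $\X$, the form $(d\log t\wedge dx_1\wedge\dots\wedge dx_n)^m$ is a regular section of $m(K_\X+X_0)$, by normality. Hence $\chi_t^n\leq CV_t$, and the maximum principle gives $\varphi_t\leq C$.

Let $\mu:\mathcal{Y}\to\X$ be a projective log resolution of $(\X,X_0)$, obtained by blowing up over $X_0$, and let $D=\sum D_i$ be its reduced central fiber. There are $a_i>0$ such that $-\sum a_iD_i$ is $\mu$-ample. So we can choose $\epsilon>0$ and Hermitian metrics on the $\cO(D_i)$, with curvature forms $\theta_i$, such that
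$$\kappa=\mu^*\big(\tfrac1m\omega_{FS}+\sqrt{-1}dt\wedge d\bar t\big)-\epsilon\sum a_i\theta_i$$
is K\"ahler over $\overline\Delta$. Let $\lambda_i=-\log\|s_i\|^2$, where $s_i$ defines $D_i$. After scaling, $0\leq\lambda_i\leq CL$ on $X_t$. Thus
$$\psi=-\frac{\epsilon}{L}\sum a_i\lambda_i+\frac{\delta}{L^2}\sum\lambda_i^2$$
is uniformly bounded. For a small fixed $\delta>0$ we have, on $X_t$,
\begin{align*}
\chi_t+\ddb\psi&\geq\frac{\kappa}{L}+\frac{2\delta}{L^2}\sum\big(\lambda_i\theta_i+\sqrt{-1}\partial\lambda_i\wedge\overline\partial\lambda_i\big)\\
&\geq\frac{c}{L^2}\Big(\kappa+\sum\sqrt{-1}\partial\lambda_i\wedge\overline\partial\lambda_i\Big).
\end{align*}
The last bracket is a smooth Hermitian metric on $T_{\mathcal{Y}}(-\log D)$, and $d\log t$ is a nowhere zero logarithmic form. By (LC), the volume form of the bracket on $X_t$ is at least $cV_t$. At a minimum of $\varphi_t-\psi$ we obtain $e^{\varphi_t}\geq cL^{-2n}$, which proves the lower bound.

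Finally, the Chern--Lu inequality gives $\Delta_t\log\tr_{\omega_t}\chi_t\geq-1-C\tr_{\omega_t}\chi_t$. The maximum principle for $\log\tr_{\omega_t}\chi_t-(C+1)\varphi_t$ then bounds $\tr_{\omega_t}\chi_t$ by a power of $L$.
\end{proof}

\subsection{A logarithmic volume estimate}
For the rest of this section $\pi$ is virtually toroidal at $x$. We first make the cover algebraic.

\begin{lemma}\label{alg}
There are a normal affine variety $W^\circ$, an \'etale morphism $(W^\circ,w)\to(Y,o)$, and a quasi-finite morphism $q:(W^\circ,w)\to(\X,x)$, both compatible with $t$, such that $\Omega_Y^m$ generates $q^*m(K_\X+X_0)$. In particular $q$ is \'etale in codimension one, and \'etale where $t\neq0$.
\end{lemma}

\begin{proof}
Let $q_0$ be the analytic map of Definition \ref{def}. Artin approximation \cite{Ar} gives a morphism $q$ on an \'etale neighborhood of $o$, with $t\circ q=\mathcal{Z}^{u_\sigma}$, which agrees with $q_0$ to any prescribed order. If the order is high, $q$ is quasi-finite at $w$ by Nakayama's lemma.

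Let $\Theta$ generate $m(K_\X+X_0)$ at $x$. By (LC), $\theta=q^*\Theta/\Omega_Y^m$ is regular at $w$. Choose regular functions $x_i$ with $(d\log t\wedge dx_1\wedge\dots\wedge dx_n)^m=h\Theta$ and $h\not\equiv0$. Then
$$\theta\cdot q^*h=\big(d\log t\wedge dq^*x_1\wedge\dots\wedge dq^*x_n/\Omega_Y\big)^m .$$
Fix a monomial valuation centered at $o$. If the order of approximation is high, its values on $q^*h$ and on the right side are the same as for $q_0$. Hence so is its value on $\theta$, which is zero for $q_0$. Thus $\theta(w)\neq0$, and we shrink $W^\circ$.
\end{proof}

Let $W$ be the normalization of $\X$ in the function field of $W^\circ$. It contains $W^\circ$ as an open subset, by Zariski's main theorem. We pull everything back to $W$ without changing notation, and write $W_t$ and $W_t^\circ$ for the fibers. We have no control of the singularities of $W$ outside $W^\circ$. The next lemma is all that we need to know about them.

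\begin{lemma}\label{logvol}
There is a finite set $\mathcal{G}\subset\cO_{W,w}^*$ such that
$$V_t\leq C\Big(\sum_{a=1}^e\gamma(f_a)+\sum_{g\in\mathcal{G}}\gamma(g)\Big)^n$$
at all points of $W^\circ_t$ where the elements of $\mathcal{G}$ are regular and nonzero.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\C(W)^*$ be generated by the monomials and by $\cO_{W,w}^*$. For $h=(h_1,\dots,h_n)$ put $J(h)=d\log t\wedge d\log h_1\wedge\dots\wedge d\log h_n$. We claim that for every valuation $v$ of $\C(W)$, of any rank, with center in $W_0$, there is $h\in\Gamma^n$ with $J(h)\neq0$ and
\begin{equation}\label{val}
v\big(\Theta_i/J(h)^m\big)\geq0\qquad\text{for all }i.
\end{equation}

Assume this. These valuations form a closed, hence quasi-compact, subset of the Zariski--Riemann space \cite[VI, \S17]{ZS}, and (\ref{val}) is an open condition. So finitely many $h$ suffice. Pass to a proper birational model of $W$ on which all the corresponding $\Theta_i/J(h)^m$ are morphisms to $\mathbb{CP}^1$. Each point of its central fiber is the center of a valuation. By compactness, $\min_h\max_i|\Theta_i/J(h)^m|$ is bounded for small $t$. Expanding the $J(h)$ multilinearly gives the lemma.

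We now prove the claim. If $v$ is centered in $W^\circ$, take the functions $1+z_j$, together with monomials whose exponents complete $u_\sigma$ to a basis of $M_\Q$.

Otherwise, choose an affine open set ${\rm Spec}\,R_0\subset W$ containing $w$ and the center of $v$. Choose $b\in R_0$ vanishing outside $W^\circ$, with $b(w)\neq0$. Then $v(b)>0$. Put $R=R_0[1/b]$ and $W'={\rm Spec}\,R\subset W^\circ$. The set
$$\fp=\{p\in R\ |\ v(p)>Nv(b)\text{ for all }N\in\mathbb{N}\}$$
is a prime ideal, and $v$ induces a valuation $\bar v$ on the fraction field of $R/\fp$. The torus orbits stratify $W'$. Let $S$ be the connected stratum containing the point $\fp$, and let $\tau$ be the corresponding face of $\sigma$.

Pull back a toric resolution of $Y$ to $W'$. Complete it to a smooth variety $\widetilde W$, proper over $W$, in which the complement $\widetilde D$ of $W'\setminus W_0$ and the part at infinity are simple normal crossing divisors. A cone of the subdivision which lies in $\tau$ and has the same dimension gives a stratum of $(\widetilde W,\widetilde D)$ mapping isomorphically to $S$. Its closure $\widetilde S$ is smooth, with simple normal crossing boundary $\partial\widetilde S$. By properness, $\bar v$ has a center $y\in\widetilde S$. This point lies over $W_0$ and is a specialization of $\fp$.

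If $\tau\neq0$, take the first $\dim\tau-1$ entries of $h$ to be monomials whose exponents, together with $u_\sigma$, restrict to a basis of the dual of the span of $\tau$. Take the other entries to be units of $R_\fp$ whose logarithmic differentials, restricted to $S$, form a basis of $\Omega^1_{\widetilde S}(\log\partial\widetilde S)$ at $y$. If $\tau=0$, take units of $R_\fp$ whose logarithmic differentials complete $d\log t$ to such a basis.

In both cases $J(h)/\Omega_Y$ is a unit of $R_\fp$, and the residue of $J(h)$ along $S$ generates $K_{\widetilde S}+\partial\widetilde S$ at $y$. By (LC), the residue of $\Theta_i$ is a regular section of $m(K_{\widetilde S}+\partial\widetilde S)$. So the restriction to $S$ of $\Theta_i/J(h)^m\in R_\fp$ is regular at $y$. This gives (\ref{val}).

It remains to move $h$ into $\Gamma^n$. Write each of the chosen units as a quotient of elements of $R\setminus\fp$. If such an element $p$ vanishes at $w$, replace it by $p+b^N$. The logarithmic vector fields $\xi$ of $Y$ act on $R$, and
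$$\frac{\xi(p+b^N)}{p+b^N}-\frac{\xi p}{p}=\frac{b^{N-1}(Np\,\xi b-b\,\xi p)}{p(p+b^N)} .$$
So for large $N$ the function $J(h)/\Omega_Y$ changes by an element of value at least $(N-N_1)v(b)$, with $N_1$ independent of $N$. Its own value is at most a fixed multiple of $v(b)$, because it is a unit of $R_\fp$. Hence this value is unchanged for large $N$, and (\ref{val}) persists.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Add the functions $1+z_j$ to $\mathcal{G}$. The pull-back of $K_\X+X_0$ to $W$ is ample. After shrinking $W^\circ$, we may therefore assume that all $g\in\mathcal{G}$ are units on $W^\circ$, and that $W^\circ=\{s\neq0\}$ for a section $s$ of the pull-back of $m'm(K_\X+X_0)$. Let
$$\rho=B+\frac{1}{mm'}\log\frac{(\sum|\Theta_i|^2)^{m'}}{|s|^2},$$
where $B\geq1$ will be large and $s$ is scaled so that $\rho\geq B$ over $\Delta$. This is an exhaustion function of $W_t^\circ$, and $\ddb\rho=\chi_t$ there. There is $N\geq1$ such that, for all large $B$, we have $\log|h|^2\leq N\rho$ for every $h\in\mathcal{G}\cup\{f_1,\dots,f_e\}$. Put
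$$\alpha_h=(N+1)\rho-\log|h|^2\geq\rho .$$

Call $I\subset\{1,\dots,e\}$ \emph{admissible} if $u_\sigma$ and the $u_a$, $a\in I$, form a basis of $M_\Q$. For such $I$, let $\mathcal{G}_I=\mathcal{G}\cup\{f_a\ |\ a\in I\}$ and
$$\psi_I=-\frac\rho4-2\sum_{h\in\mathcal{G}_I}\big(\log\alpha_h+(N+1)^2\log\rho\big).$$
This combines the usual Poincar\'e type potential with a pole at infinity, as in Tsuji's trick \cite{Ts}.

\begin{lemma}\label{barrier}
For suitable constants $A$ and $B$, we have on $W_t^\circ$
$$\varphi_t\geq\psi_I-C,\qquad |d\log h|^2_{\omega_t}\leq C\alpha_h^2\,e^{A(\varphi_t-\psi_I)}\quad\text{for }h\in\mathcal{G}_I .$$
\end{lemma}

\begin{proof}
Since $\partial\alpha_h=(N+1)\partial\rho-d\log h$ and $\alpha_h\geq\rho$,
$$\ddb(-2\log\alpha_h)\geq\frac{\gamma(h)}{\alpha_h^2}-2(N+1)^2\frac{\sqrt{-1}\partial\rho\wedge\overline\partial\rho}{\rho^2}-\frac{2(N+1)}{B}\chi_t .$$
The $\log\rho$ term in $\psi_I$ cancels the middle term, at the cost of a further $O(1/B)\chi_t$. So for large $B$,
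$$\beta:=\chi_t+\ddb\psi_I\geq\frac12\chi_t+\sum_{h\in\mathcal{G}_I}\frac{\gamma(h)}{\alpha_h^2}.$$
On a fiber, each $d\log f_b$ is a constant linear combination of the $d\log f_a$, $a\in I$. Since all $\alpha_h\geq1$, Lemma \ref{logvol} gives
$$\beta^n\geq\Big(\prod_{h\in\mathcal{G}_I}\alpha_h^{-2}\Big)\Big(\sum_{h\in\mathcal{G}_I}\gamma(h)\Big)^n\geq c\,e^{\psi_I}V_t .$$
The function $\varphi_t-\psi_I$ attains its minimum on $W_t^\circ$, and $\omega_t\geq\beta$ at a minimum point. This proves the first inequality.

For the second, we may assume $d\log h\not\equiv0$ on $W_t^\circ$. Consider
$$G=\log|d\log h|_{\omega_t}^2-2\log\alpha_h-A(\varphi_t-\psi_I).$$
After multiplication by a fixed power of $s$, the form $d\log h$ extends over $W\setminus W_0$ as a twisted section of the pull-back of $\Omega^1_{\X/\mathsf{C}}$. Hence $|d\log h|^2_{\omega_t}\leq C(t)e^{N'\rho}$ with $N'$ independent of $t$. Take $A>4N'+1$. Then $G\to-\infty$ at infinity, so $G$ attains its maximum.

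The Bochner formula gives $\Delta_t\log|d\log h|^2_{\omega_t}\geq-1$. For large $B$ we also have $\ddb(-2\log\alpha_h)\geq-\frac14\chi_t\geq-\frac12\beta$. At the maximum of $G$, therefore,
$$0\geq-1-\tfrac12\tr_{\omega_t}\beta+A(\tr_{\omega_t}\beta-n).$$
Thus $\alpha_h^{-2}|d\log h|^2_{\omega_t}\leq\tr_{\omega_t}\beta\leq C$ at that point. By the first inequality, $G\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\epsilon$, identify $\fU_\epsilon=\{|f_a|<\epsilon,\ |z_j|<\epsilon\}\subset Y$ with a relatively compact neighborhood of $w$ in $W^\circ$. On it $\rho$ is bounded, $\alpha_g\asymp1$ for $g\in\mathcal{G}$, and $\alpha_{f_a}\asymp\ell_a$. Thus $e^{\psi_I}\asymp\prod_{a\in I}\ell_a^{-2}$.

Given $p\in\fU_{\epsilon^2}\cap Y_t$, choose an admissible $I$ minimizing $\prod_{a\in I}\ell_a(p)$. Write $u_b\equiv\sum_{a\in I}c_{ba}u_a$ modulo $\Q u_\sigma$. If $c_{ba}\neq0$, then replacing $a$ by $b$ gives an admissible set, so $\ell_b(p)\geq\ell_a(p)$. The equations
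$$f_a=f_a(p)\exp\big(\ell_a(p)\zeta_a\big)\quad(a\in I),\qquad z_j=z_j(p)+\zeta_j'$$
define a local biholomorphism from $\C^n$ to $Y_t$ sending $0$ to $p$. On the polydisc of radius $\delta$ we have $|\ell_b-\ell_b(p)|\leq C\delta\,\ell_b(p)$ for all $b$. So for a small $\delta$ independent of $p$ and $t$, this polydisc maps into $\fU_\epsilon$, and $\varpi_t$ pulls back to a metric uniformly equivalent to the Euclidean one.

Let $(g_{i\bar j})$ be the pull-back of $\omega_t$. By Lemma \ref{alg}, $V_t$ pulls back to a volume form comparable with $\prod_{a\in I}\ell_a(p)^2$ times the Euclidean one. Therefore
$$\det(g_{i\bar j})\asymp e^{\varphi_t-\psi_I}.$$
Since ${\rm Ric}(\omega_t)=-\omega_t$, the Ahlfors--Schwarz lemma for volume forms gives $\det(g_{i\bar j})\leq C$ on the polydisc of radius $\delta/2$. By Lemma \ref{barrier}, $\varphi_t-\psi_I$ is bounded there, and so are the $\omega_t$-norms of the differentials of all the coordinates. Hence $(g_{i\bar j})$ is bounded below. Its determinant is bounded above, so it is uniformly equivalent to the identity. This proves $q^*\omega_t\asymp\varpi_t$.

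The bounded function $\Phi=\log\det(g_{i\bar j})$ satisfies $\Phi_{i\bar j}=g_{i\bar j}$ and $\det(\Phi_{i\bar j})=e^\Phi$. The complex Evans--Krylov estimate \cite{W} and the Schauder estimates bound all its derivatives at $0$. This bounds $\nabla^k\Rm(\omega_t)$ at $p$. Finally, $q(\fU_{\epsilon^2})$ is a neighborhood of $x$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

If $n=1$, then $X_0$ is nodal and $\pi$ is virtually toroidal everywhere. So let $n\geq2$. We assume that for some neighborhood $\fU$ of $x$ and some sequence $t_j\to0$,
\begin{equation}\label{hyp}
\Lambda_j:=1+\sup_{\fU\cap X_{t_j}}|\Rm(\omega_{t_j})|=o(L_j/\log L_j),\qquad L_j=-\log|t_j|^2 .
\end{equation}
We shall prove that $\pi$ is virtually toroidal at $x$.

Let $U$ be an affine neighborhood of $x$, embedded in an affine space, on which $m(K_\X+X_0)$ has a generator $\Theta$. Let $U^\circ\subset U$ be the smooth locus of $\pi$. Its complement has codimension at least two, because $X_0$ is reduced. Let $T$ be the relative tangent bundle of $U^\circ$. For an $n$-tuple $\eta=(\eta_1,\dots,\eta_n)$ of covectors in $T_p^*$, put
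$$\mathfrak{d}(\eta)=(d\log t\wedge\eta_1\wedge\dots\wedge\eta_n)^m/\Theta,\qquad|\det\eta|=|\mathfrak{d}(\eta)|^{1/m}.$$
The reflexive extension $\mathcal{S}_k$ of ${\rm Sym}^kT$ to $U$ is generated by finitely many sections $s_{k,i}$. We regard them as polynomial functions on $T^*$, and for a single covector $\eta_1$ we put
$$\|\eta_1\|_k=\max_i|s_{k,i}(\eta_1)|^{1/k}.$$

\subsection{Symmetric tensors}
The embedding of $U$ makes ${\rm Sym}^kT$ a subbundle of a trivial bundle on $U^\circ$. So $\mathcal{S}_k$ is a subsheaf of a free sheaf, with torsion free quotient. We write $|\cdot|$ for the resulting Euclidean norm.

\begin{lemma}\label{div}
Given $k$ and a neighborhood $\fU'$ of $x$, there are a neighborhood $\fU_k$ of $x$ and a constant $C_k$ with the following property. For small $t\neq0$, every bounded holomorphic section $s$ of ${\rm Sym}^kT$ on $\fU'\cap X_t$ can be written on $\fU_k\cap X_t$ as $\sum h_is_{k,i}$, with $\sup|h_i|\leq C_k\sup|s|$.
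\end{lemma}

\begin{proof}
Choose a finite map $\nu$ from a neighborhood of $x$ in $\fU'$ onto a polydisc in $\C^n\times\C$, with last component $t$ and $\nu^{-1}(0)=\{x\}$. Let $e_a$ be generators of $\nu_*\cO$. The map $s\mapsto({\rm Tr}(e_as))_a$ embeds $\nu_*\mathcal{S}_k$ in a free sheaf $\mathcal{L}_0$. It stays injective modulo $t$, since $\mathcal{S}_k/t\mathcal{S}_k$ is a subsheaf of a free sheaf on the reduced space $X_0$. So its cokernel has no $t$-torsion. Take a free resolution
$$\cdots\to\mathcal{L}_2\xrightarrow{d_2}\mathcal{L}_1\xrightarrow{d_1}\mathcal{L}_0$$
of the cokernel in which $d_1$ is given by the generators $e_as_{k,i}$. It restricts to a resolution on $t=0$.

For a compact polycylinder $K\subset\C^n$, let $B_i$ be the Banach space of ${\rm rk}\,\mathcal{L}_i$-tuples of functions continuous on $K$ and holomorphic inside. Douady's privileged neighborhood theorem \cite[\S7]{Do} gives arbitrarily small neighborhoods $K$ of $0$ such that, at $t=0$, the complex $B_2\to B_1\to B_0$ is exact and $d_1(0)$ has closed range. Thus each $\xi\in B_1$ is $\xi'+d_2(0)\xi''$ with $\|\xi'\|\leq C\|d_1(0)\xi\|$ and $\|\xi''\|\leq C\|\xi\|$. Consequently
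$$\|\xi-d_2(t)\xi''\|\leq C\|d_1(t)\xi\|+C|t|\,\|\xi\| .$$
Apply this to $\xi$ of nearly minimal norm with $d_1(t)\xi$ prescribed. For small $t$, it shows that every element of the range of $d_1(t)$ has a preimage of at most $C$ times its norm.

By Cartan's Theorem B, the traces of $s$ lie in this range. They are bounded by $C\sup|s|$. A preimage gives the required $h_i$, because the trace map is injective on $X_t$.
\end{proof}

The next proposition is the only place where (\ref{hyp}) is used. Its proof follows Demailly's idea \cite{De} of taking high tensor powers to dilute a fixed loss in the extension theorem.

\begin{proposition}\label{det}
There is an integer $N$ such that, for every $k\geq1$,
\begin{equation}\label{key}
|\det\eta|\leq C_k|t|^{-N/k}\prod_{a=1}^n\|\eta_a\|_k
\end{equation}
for all $\eta_1,\dots,\eta_n\in T_p^*$ and all $p\notin X_0$ in a neighborhood of $x$ depending on $k$.
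\end{proposition}

\begin{proof}
We use the Ohsawa--Takegoshi theorem in the following form \cite{Oh,GZ}. Let $F$ be a Nakano semipositive bundle on a Stein $n$-manifold, and let $\zeta$ be a holomorphic map to the unit ball of $\C^n$ with regular value $0$. If $\zeta(p)=0$ and $v\in F_p$, then $d\zeta_1\wedge\dots\wedge d\zeta_n\otimes v$ is the value at $p$ of a holomorphic $F$-valued $n$-form of $L^2$ norm at most $C(n)|v|$.

We may assume that $\fU$ is the intersection of $U$ with a small ball around $x$. Let $\fU'$ be given by the ball of half the radius. Define $\Phi$ by $\omega_t^n=e^\Phi|\Theta/(d\log t)^m|^{2/m}$. Then $\ddb\Phi=\omega_t$ on $\fU\cap X_t$. By Proposition \ref{rough}, $-C\log L\leq\Phi\leq C$. In particular
\begin{equation}\label{wedge}
|\det\eta|\leq C|\eta_1\wedge\dots\wedge\eta_n|_{\omega_t}.
\end{equation}

The values of $\mathfrak{d}$ on $n$-tuples of differentials of coordinates are regular functions on $U$ with no common zero outside $X_0$. So the Nullstellensatz gives an integer $N_0$ with the following property. For each $p\in\fU'\cap X_t$ there is an affine linear map $\zeta$ to $\C^n$, with $\zeta(p)=0$ and $|\zeta|<1$ on $\fU$, such that $|\det d\zeta|(p)\geq c|t|^{N_0}$. By Bertini's theorem, a small perturbation makes $0$ a regular value on $\fU\cap X_t$.

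Fix $k$ and let $t=t_j$. Give $F={\rm Sym}^kT\otimes K_{X_t}^{-1}$ the metric induced by $\omega_t$, multiplied by $e^{-A_k\Lambda_j\Phi}$. For a suitable $A_k$ depending only on $n$ and $k$, it is Nakano semipositive on $\fU\cap X_t$. Let $v\in T_p$ be an $\omega_t$-unit vector. The extension theorem and (\ref{wedge}) give a holomorphic section $s$ of ${\rm Sym}^kT$ on $\fU\cap X_t$ with $s(p)=v^k$ and
$$\int_{\fU\cap X_t}|s|^2_{\omega_t}\,\omega_t^n\leq C|t|^{-2N_0}\exp(CA_k\Lambda_j\log L_j)=|t|^{-2N_0-o(1)}.$$
The last equality is (\ref{hyp}). Since $\omega_t\geq L^{-C}\chi_t$, the same bound holds with the Euclidean norm and the Euclidean volume. The mean value inequality on analytic subsets of a ball gives $\sup_{\fU'\cap X_t}|s|\leq|t|^{-N_0-1}$ for $j\geq j(k)$, uniformly in $p$ and $v$.

Now let $p\in\fU_k\cap X_{t_j}$ and $\eta_a\in T_p^*$. Choose $v$ with $\eta_a(v)=|\eta_a|_{\omega_t}$. By Lemma \ref{div},
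$$|\eta_a|_{\omega_t}^k=|s(\eta_a)|\leq C_k|t|^{-N_0-1}\|\eta_a\|_k^k .$$
Together with (\ref{wedge}), this proves (\ref{key}) on $\fU_k\cap X_{t_j}$ for $j\geq j(k)$, with $N=n(N_0+1)$.

To pass to all $t$, consider
$$R=|t|^{mN}|\mathfrak{d}(\eta)|^k\Big/\prod_a\|\eta_a\|_k^{mk}.$$
This is a continuous function on the $n$-fold fiber product of the projectivization of $T^*$ over $U\setminus X_0$. Its reciprocal is the maximum of the moduli of finitely many rational functions. Take a smooth model, proper over $U$, on which these functions generate an invertible fractional ideal. There $R$ is locally comparable with the modulus of a single rational function, whose poles lie over $X_0$.

If a polar divisor met the preimage of $\fU_k$, then $R$ would tend to infinity at the center of a small disc transverse to it at a general point. But this disc meets the fibers $t=t_j$ at points tending to its center, and $R$ is bounded at those points. So there is no such divisor, and $R$ is bounded over a smaller neighborhood of $x$.
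\end{proof}

\subsection{The coframe bundle}
Greb, Kebekus and Peternell \cite{GKP} showed that flat sheaves on a klt variety become locally free on a cover unramified in codimension one. We reach the same conclusion for $T$ from (\ref{key}), by a different method.

Let $\mathcal{M}^\circ\to U^\circ$ be the vector bundle of $n$-tuples of covectors, of rank $r=n^2$. Let $S=\bigoplus_kS_k$ be its ring of regular functions, graded by degree along the fibers. It is a normal domain, and $S_0=\cO(U)$.

We use the following results of \cite[Theorem 1.2, Corollary 3.9.2]{BCHM}. Let $(P,B)$ be a $\Q$-factorial klt pair, projective over $U$, with $B$ a $\Q$-divisor big over $U$ and $K_P+B$ pseudo-effective over $U$. Then the pair has a $\Q$-factorial minimal model over $U$, on which $K+B$ is semiample, and its log canonical ring is finitely generated.

\begin{lemma}\label{fg}
After shrinking $U$, the algebra $S$ is finitely generated.
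\end{lemma}

\begin{proof}
Let $P^\circ$ be the bundle of lines in $\mathcal{M}^\circ$, so that $S_k=H^0(P^\circ,\cO(k))$. Fix a multiple $l\geq2$ of $m$ with $k=lr>nN$. The generator $\Theta$ identifies $\cO(k)$ with $-lK_{P^\circ}$. Let $g_1,\dots,g_b$ generate the $\cO(U)$-module $S_k$. They have no common zero on $P^\circ$, since $U^\circ$ is quasi-affine.

We first show that the measure $(\max|g_i|)^{-2/l}$ on $P^\circ$ has finite mass over a neighborhood of $x$. By polar coordinates in the fibers, this mass is a constant times
\begin{equation}\label{int}
\int{\rm Vol}\big\{\eta\in\mathcal{M}^\circ_p\ \big|\ \max|g_i(\eta)|\leq1\big\}\;|t^m\Theta|^{2/m}(p),
\end{equation}
where volume on $T_p^*$ is normalized by $|\det|$. The functions $s_{k,i}(\eta_a)$ belong to $S_k$. So the set in (\ref{int}) is contained in $K_p^n$, where $K_p=\{\|\cdot\|_k\leq C\}\subset T_p^*$ is compact.

Choose $n$ elements of $K_p$ with $|\det|$ maximal. By Cramer's rule, $K_p$ lies in the polydisc that they span. So ${\rm Vol}(K_p)\leq C|t|^{-2N/k}$ by (\ref{key}), and the volume in (\ref{int}) is at most $C|t|^{-2nN/k}$. This is integrable, because $(U,\frac{nN}{k}X_0)$ is klt.

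Let $P$ be a smooth completion of $P^\circ$, projective over $U$. We choose it so that $P\setminus P^\circ=\sum F_i$ has simple normal crossings and the moving part of the linear system spanned by the $g_i$ is free. Let $H$ be a general member of the moving part. Then
$$K_P+\tfrac1lH\sim_\Q\sum a_iF_i,$$
where the measure above is comparable with $|y|^{2a_i}$ times a smooth volume form at a general point of $F_i=\{y=0\}$. Shrink $U$ so that the image of every $F_i$ contains $x$. Finiteness of the mass gives $a_i>-1$ for all $i$.

Choose rational numbers $0\leq b_i<1$ with $a_i+b_i>0$, and put $B=\frac1lH+\sum b_iF_i$. Then $(P,B)$ is klt, $B$ is big over $U$, and
$$K_P+B\sim_\Q F:=\sum(a_i+b_i)F_i .$$
Let $P'$ be a minimal model over $U$, and let $B',F'$ be the transforms of $B,F$. For sufficiently divisible $j$ we have $H^0(P',jF')=H^0(P,jF)=\cO(U)$, because $\cO(P^\circ)=\cO(U)$. As $F'$ is semiample, this forces $F'=0$. Thus every $F_i$ is contracted. No other divisor is contracted, since contracted divisors lie in the stable base locus of $K_P+B$. So $P'$ and $P^\circ$ are isomorphic in codimension one.

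For small rational $\delta>0$ the pair $(P',(1+\delta)B')$ is klt, and $K_{P'}+(1+\delta)B'\sim_\Q\delta B'$ corresponds to a positive multiple of $\cO(1)$. Hence a Veronese subring of $S$ is finitely generated. Since $S$ is a domain, so is $S$.
\end{proof}

\begin{proposition}\label{free}
There is a quasi-finite morphism $(Z,z)\to(U,x)$ from a normal variety, \'etale in codimension one and over $U^\circ$, such that the sheaf of vector fields on $Z$ annihilating $t$ is free.
\end{proposition}

\begin{proof}
By Lemma \ref{fg}, $\mathcal{P}={\rm Spec}\,S[1/\mathfrak{d}]$ is a normal affine variety. The preimage of $U^\circ$ in it is the coframe bundle $\mathcal{P}^\circ$ of $T$. Since $\cO(\mathcal{P})=\cO(\mathcal{P}^\circ)$, the complement of $\mathcal{P}^\circ$ has codimension at least two. The group $G=GL_n(\C)$ acts on $\mathcal{P}$, and the ring of invariants is $\cO(U^\circ)=\cO(U)$. Let $z$ be a point of the closed orbit over $x$. Its stabilizer $G_z$ is reductive, by Matsushima's theorem. We claim that $G_z$ is finite.

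If not, $G_z$ contains a one-parameter subgroup $\lambda$ with a positive weight on $\C^n$. Embed $\mathcal{P}$ equivariantly in a representation of $G$, and let $b\geq1$ bound the absolute values of the weights of $\lambda$ on it. Take a holomorphic arc $\eta(\tau)$ in $\mathcal{P}$ with $\eta(0)=z$ on which $t$ is not identically zero, say $|t|\asymp|\tau|^a$. The points
$$\eta'(\tau)=\lambda(|\tau|^{-1/b})\,\eta(\tau)=z+\lambda(|\tau|^{-1/b})\big(\eta(\tau)-z\big)$$
stay in a compact subset of $\mathcal{P}$.

For small $\tau\neq0$, both $\eta(\tau)$ and $\eta'(\tau)$ are coframes at the same point of $U\setminus X_0$, and this point tends to $x$. The functions $s_{k,i}(\eta_j)$ and $1/\mathfrak{d}$ are regular on $\mathcal{P}$. So for each $k$, all members of both coframes have bounded $\|\cdot\|_k$, and $|\det\eta(\tau)|\geq c$. By Cramer's rule and (\ref{key}), the entries of the transition matrix $\lambda(|\tau|^{-1/b})$ are at most $C_k|\tau|^{-aN/k}$. But the norm of this matrix is at least $c|\tau|^{-1/b}$. This is a contradiction for $k>abN$, and the claim follows.

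Luna's \'etale slice theorem \cite{Lu} now gives a locally closed $G_z$-invariant affine subvariety $Z\ni z$ such that $G\times^{G_z}Z\to\mathcal{P}$ and $Z/G_z\to U$ are \'etale. As $G_z$ is finite, $G\times Z\to\mathcal{P}$ is \'etale and $Z\to U$ is quasi-finite. It follows that $Z$ is normal, that $Z^\circ=Z\cap\mathcal{P}^\circ$ has complement of codimension at least two, and that $Z^\circ\to U^\circ$ is \'etale. The inclusion $Z^\circ\subset\mathcal{P}^\circ$ trivializes the pull-back of $T$. The sheaf in the statement is reflexive, so it is free.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
The last step is a relative Lipman--Zariski statement. Bergner \cite{Be} proved that a log canonical pair is toroidal if its sheaf of logarithmic $1$-forms is locally free and locally generated by closed forms. We need a version for the relative sheaf, without closedness. As in \cite{Be,Dr}, we begin by lifting vector fields to a functorial resolution.

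\begin{proposition}\label{LZ}
Let $Z$ be a normal variety of dimension $n+1$, and let $t$ be a regular function which is a smooth morphism outside $Z_0={\rm div}(t)$. Suppose that $(Z,Z_0)$ is log canonical, and that the vector fields annihilating $t$ form a free sheaf, with basis $\xi_1,\dots,\xi_n$. Then at every $z\in Z_0$ the analytic germ $(Z,z,t)$ is isomorphic to the germ of a toric model at its base point.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Suppose that $(\xi_ih)(z)\neq0$ for some $i$ and some $h\in\fm_z$. The flow of $\xi_i$ preserves $t$ and splits the germ as $\{h=0\}\times\C$. The first factor satisfies the hypotheses near $z$, so we are done. We may therefore assume that all $\xi_i$ vanish at $z$. We also take $Z$ affine.

\emph{Step 1: a logarithmic frame.} Let $\mu:\widetilde Z\to Z$ be the functorial log resolution of $(Z,Z_0)$, with reduced central fiber $D=\sum D_i$. The $\xi_i$ lift to sections of $T_{\widetilde Z}(-\log D)$ (see \cite[3.9]{K1} and \cite[\S4]{GKK}). They lie in the vector bundle $\mathcal{T}$ defined by
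$$0\to\mathcal{T}\to T_{\widetilde Z}(-\log D)\xrightarrow{d\log t}\cO_{\widetilde Z}\to0 .$$
Let $\Omega$ be the generator of $K_Z+Z_0$ whose contraction with $\xi_1\wedge\dots\wedge\xi_n$ is $d\log t$. By log canonicity, $\mu^*\Omega$ is a regular section of $K_{\widetilde Z}+D$. The contraction identity then shows that $\mu^*\Omega$ is a generator and that the $\xi_i$ form a frame of $\mathcal{T}$.

Since $Z$ is klt, it has rational singularities. Thus $H^1(\widetilde Z,\mathcal{T})=H^1(\widetilde Z,\cO)^n=0$, and there is a logarithmic vector field $\xi_0$ with $\xi_0t=t$. So $\xi_0,\dots,\xi_n$ is a frame of $T_{\widetilde Z}(-\log D)$. By normality, $\xi_0$ descends to $Z$.

\emph{Step 2: a zero-dimensional stratum.} The fields $\xi_1,\dots,\xi_n$ span the tangent spaces of all strata of $D$, and their flows preserve $\mu^{-1}(z)$. So $\mu^{-1}(z)$ is a union of strata. Let $E$ be a minimal one. It is smooth, connected and projective, and it meets only those $D_i$ that contain it. Consider the residue sequence
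$$0\to\Omega^1_E\to\Omega^1_{\widetilde Z}(\log D)|_E\to\bigoplus_{D_i\supset E}\cO_E\to0 .$$
Its last two terms are trivial and $E$ is compact, so it splits. Up to a constant, its extension class consists of the classes $c_1(\cO(D_i)|_E)\in H^1(E,\Omega_E^1)$. Hence every $D_i$ is numerically trivial on $E$. But some divisor supported on $D$ is $\mu$-ample. Therefore $E$ is a point $y$.

\emph{Step 3: monomial coordinates.} Choose positive numbers $\lambda_0,\dots,\lambda_n$, linearly independent over $\Q$. By Steps 1 and 2, some constant linear combination $\xi$ of $\xi_0,\dots,\xi_n$ vanishes at $y$ and has these eigenvalues there. By Poincar\'e's linearization theorem \cite[\S5]{IY}, there are holomorphic coordinates $y_0,\dots,y_n$ at $y$ with $\xi=\sum\lambda_iy_i\,\partial/\partial y_i$. Every generalized eigenfunction of $\xi$ at $y$ is then a constant times a monomial. This applies to $t$, so $D=\{y_0\cdots y_n=0\}$.

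The field $\xi$ preserves $\fm_z=\cO_{Z,z}\cap\fm_y$. Izumi's theorem \cite{Iz} bounds the order of a function at $y$ linearly in terms of its order at the normal point $z$. Hence $\cO_{Z,z}\cap\fm_y^k\subset\fm_z^2$ for large $k$. So $\fm_z/\fm_z^2$ is a subquotient of $\fm_y/\fm_y^k$, and the eigenvalues of $\xi$ on it are positive.

Embed $(Z,z)$ minimally in $(\C^e,0)$ and extend $\xi$ to the ambient space. Since its eigenvalues are positive, the Poincar\'e--Dulac theorem \cite[\S5]{IY} gives holomorphic coordinates $f_1,\dots,f_e$ in which $\xi$ is polynomial and has only resonant terms. Each $f_a$ is then a generalized eigenfunction. After scaling, it pulls back to a monomial $y^{u_a}$ with $u_a\neq0$.

Let $Y$ be the affine toric variety of the monoid generated by the $u_a$. The germ $(Z,z)$ satisfies the binomial equations of $Y$. The germ of $Y$ at the origin is irreducible, of dimension at most $n+1$. So the two germs coincide, and $Y$ is normal. The eigenfunction $t$ is a constant multiple of a monomial on $Y$, and the torus action removes the constant.

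The reduced divisor $Z_0$ is thus contained in the toric boundary $\partial Y$. If $\Omega_Y$ is the toric logarithmic volume form, then $\Omega=g\,\Omega_Y$ with ${\rm div}(g)=\partial Y-Z_0$. Both forms generate $K_{\widetilde Z}+D$ at $y$, so $g(z)\neq0$. Hence $t$ vanishes to order one along every toric divisor, and $Y$ is a toric model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If the conclusion fails, then (\ref{hyp}) holds for some $\fU$ and some sequence. Let $(Z,z)$ be given by Proposition \ref{free}. The pair $(Z,Z_0)$ is log canonical, because $Z\to U$ is quasi-finite and \'etale in codimension one. By Proposition \ref{LZ}, $(Z,z)$ is the germ of a toric model. So $\pi$ is virtually toroidal at $x$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm01} and Corollary \ref{coro}]
Theorem \ref{thm01} and the first assertion of the corollary follow from Theorems \ref{main} and \ref{main2} and the compactness of $X_0$.

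The germ of a toric model at any point of its central fiber is again the germ of a toric model. So, with $q$ as in Lemma \ref{alg}, $\pi$ is virtually toroidal at all points of $q(W^\circ)\cap X_0$. The set $q(W^\circ)$ is Zariski open, since $q$ is quasi-finite and dominant and $\X$ is normal. Hence $\Sigma$ is Zariski closed.

Outside a subset of dimension at most $n-2$, the semi-log canonical variety $X_0$ is smooth or nodal. At a smooth point, $\pi$ is smooth. At a nodal point, $\X$ has an equation $y_1y_2=t^kF(y_3,\dots,y_{n+1},t)$ with $F|_{t=0}\not\equiv0$. At a general point of the double locus $F$ is a unit, and we obtain the toric model $y_1y_2=t^k$. Hence $\dim\Sigma\leq n-2$.
\end{proof}

\end{document}
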